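\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Random Wronskians: A Near-Sextic Upper Bound\\
for the Infinitesimal Hilbert Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds for Hilbert numbers are usually obtained by producing simple
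zeros of a first-order Melnikov function. The infinitesimal Hilbert 16th
problem asks how many zeros such a function can have. The published uniform
upper bounds are doubly exponential in the degree, while a recent
construction of Lundberg gives a quartic lower bound.

We prove that the integral of a rational one-form of degree $n$ over a family
of ovals of a rational function of degree $n$ has $O(n^6\ln^2n)$ isolated
zeros. If the numerator of the form has degree $m$, the bound is
$O(n^6\ln^2n+n^3m)$. The constants are absolute, and no nondegeneracy is
assumed. The proof compares the Wronskians of a random basis of periods with
logarithmic potentials defined by the Hodge metric. Clusters of critical
values are handled by a Descartes rule for long annuli whose cost does not
depend on their modulus.
\end{abstract}

\section{Introduction}

Let $H(d)$ be the Hilbert number, the supremum of the number of limit cycles
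of a real planar polynomial vector field of degree at most $d$. The standard
way to bound $H(d)$ from below is to perturb an integrable field and exhibit
simple zeros of its first-order Melnikov function. This paper bounds the number
of such zeros from above.

Let $A,B,V\in\R[x,y]$ have degree at most $n$, and let $\eta$ be a real
polynomial one-form with coefficients of degree at most $m$. Put
\[
 F=A/B,\qquad \omega=\eta/V .
\]
An \emph{oval} is a simple closed curve in $\{BV\ne0\}\subset\R^2$ on which
$F$ is constant and $dF\neq0$. We orient it counterclockwise. A \emph{period
annulus} is a continuous family of ovals $\delta(t)\subset\{F=t\}$ over an open
interval. It carries the analytic function
\begin{equation}\label{eq:I}
 I(t)=\oint_{\delta(t)}\omega .
\end{equation}
Let $Z(n,m)$ be the supremum of the number of distinct zeros of the functions
\eqref{eq:I} that are not identically zero. The case $B=V=1$ is the
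infinitesimal Hilbert 16th problem for Abelian integrals. Denominators
appear in Arnold's question on perturbations of integrable systems
\cite[Problem 1989-17]{Arnold}.

In 1984, Varchenko \cite{Varchenko} and Khovanskii \cite{Khovanskii} proved
that Abelian integrals of a given degree have a uniformly bounded number of
zeros. Their arguments give no estimate. Binyamini, Novikov, and Yakovenko
\cite{BNY} obtained an explicit uniform bound of the form $2^{2^{n^{O(1)}}}$
for $m\le n$. Binyamini and Dor \cite{BD} then gave a bound that is linear in
$m$, with a coefficient doubly exponential in $n$. These are the best published
uniform bounds known to us. The finiteness of $H(d)$ itself is asserted in a
recent manuscript \cite{OpenAI}, which we do not use.

On the side of lower bounds, Christopher and Lloyd \cite{CL} proved
$H(d)=\Omega(d^2\ln d)$. Qin and Sun \cite{QS} gained a further logarithm by
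realizing Melnikov zeros on many period annuli at once, and Liu, Qin, and Sun
\cite{LQS} gained a power of $d$. Lundberg \cite{Lundberg} reached
$H(d)=\Omega(d^4)$ with a single function of the form \eqref{eq:I}. Our main
result places $Z(n,n)$ within a factor $n^{2+o(1)}$ of his example.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$ and $m\ge0$,
\begin{equation}\label{eq:main}
 Z(n,m)\le C\,(n^6\ln^2n+n^3m).
\end{equation}
For given $F$ and $\omega$, the number of ovals, in all period annuli together,
at which $I$ has an isolated zero is at most $Cn^2(n^6\ln^2n+n^3m)$.
\end{theorem}

\begin{corollary}\label{cor:cycles}
For $n\ge24$,
\[
 \lfloor n/12\rfloor^4\le Z(n,n)\le Cn^6\ln^2n .
\]
Moreover, let $d\ge2$, and let a vector field of degree at most $d$ have a first
integral $F=A/B$ with $\deg A,\deg B\le d$. Consider its closed orbits along
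which $B\ne0$ and $dF\ne0$. For any perturbation of degree at most $d$, simple
zeros of the first-order Melnikov functions on these orbits produce at most
$Cd^8\ln^2d$ limit cycles.
\end{corollary}

We start from a Rolle-type inequality of Voorhoeve and van der Poorten
\cite{VP}, which bounds the zeros of a linear combination by the zeros of
successive Wronskians. It gives polynomial bounds when the Wronskians are
explicit, as in \cite{KPT,BKLNZ}. The first difficulty here is that the
intermediate Wronskians of periods are transcendental, and no simpler than $I$.
We therefore choose the basis of periods at random, using the Hodge metric.
The logarithm of each Wronskian is then close in mean to a single-valued
function on the plane. That function is a logarithmic potential of mass
$O(n^4+nm)$. The potentials are Hodge-theoretic versions of the norms of
associated curves in the theory of Weyl and Ahlfors \cite{Weyl}. The averaging
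is related to the estimate of oscillation by Frenet curvatures in \cite{NY}.

The second difficulty is that critical values can form clusters separated by
annuli of arbitrarily large modulus. A decomposition into such annuli was used
in \cite{BNY}, with zeros counted by the argument principle as in \cite{RY}.
That count multiplies the number of periods by the variation of their
arguments, which is too large for \eqref{eq:main}. Instead, we select Laurent
coefficients of maximal determinant at the two ends of the annulus. They
determine a Chebyshev system of perturbed monomials whose span contains all
periods. Its dimension is controlled by the growth of one determinant.

Section~\ref{sec:wronskians} contains three elementary estimates.
Section~\ref{sec:descartes} proves the Descartes rule for long annuli.
Section~\ref{sec:hodge} constructs the potentials, and Section~\ref{sec:local}
derives the local zero counts. Theorem~\ref{thm:main} and
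Corollary~\ref{cor:cycles} are proved in Section~\ref{sec:proof}. Throughout,
$C$ denotes a positive absolute constant that may change from line to line.
Constants in $O(\cdot)$ near a singular value may depend on the data.

\section{Estimates for Wronskians}\label{sec:wronskians}

For linearly independent analytic functions $f_1,\dots,f_k$, write
$W_j=W(f_1,\dots,f_j)$ for the Wronskian, with $W_0=1$. We use the classical
identity
\begin{equation}\label{eq:jacobi}
 \left(\frac{W(f_1,\dots,f_{j-1},y)}{W_j}\right)'
 =\frac{W_{j-1}\,W(f_1,\dots,f_j,y)}{W_j^2}.
\end{equation}

\begin{lemma}[Rolle inequality, cf.\ \cite{VP}]\label{lem:rolle}
Let the $f_i$ be real analytic on a compact interval, and let $\#f$ be the
number of zeros of $f$ there, with multiplicity. Every nonzero real linear
combination $y$ of the $f_i$ satisfies
\[
 \#y\le k+3\sum_{j=1}^k\#W_j .
\]
\end{lemma}

\begin{proof}
Put $y_j=W(f_1,\dots,f_j,y)$, so that $y_0=y$. Let $r\le k$ be the first index
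with $y_r\equiv0$. By \eqref{eq:jacobi}, $y_{r-1}$ is a constant multiple of
$W_r$. For $j<r$, apply Rolle's theorem to $y_{j-1}/W_j$ between its poles. This
gives
\[
 \#y_{j-1}\le\#y_j+\#W_{j-1}+2\,\#W_j+1 .
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}[Evaluation determinants]\label{lem:evaluation}
Let the $f_i$ be holomorphic near a piecewise smooth arc $\Gamma$ of length
$|\Gamma|$ that ends at $z_*$. Suppose that no $W_j$ vanishes on $\Gamma$. For
all $z_1,\dots,z_k\in\Gamma$,
\[
 \ln\bigl|\det(f_i(z_l))\bigr|
 \le\ln|W_k(z_*)|+2\sum_{j=1}^k\Var_\Gamma\ln|W_j|+k|\Gamma| ,
\]
where $\Var_\Gamma$ denotes total variation along $\Gamma$.
\end{lemma}

\begin{proof}
On the span of the $f_i$, define the functionals
\[
 \zeta_j(z)\colon y\longmapsto W(f_1,\dots,f_{j-1},y)(z)/W_{j-1}(z).
\]
The functional $\zeta_1(z)$ is evaluation at $z$, and
$(\zeta_1\wedge\dots\wedge\zeta_k)(f_1,\dots,f_k)=W_k$. By \eqref{eq:jacobi},
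\[
 \zeta_j'=a_j\zeta_j+\zeta_{j+1},\qquad
 a_j=W_j'/W_j-W_{j-1}'/W_{j-1},\qquad \zeta_{k+1}=0 .
\]
Expand a constant alternating form $\Xi$ in the exterior products of the
$\zeta_j(z)$, and let $\|\Xi\|_z$ be the sum of the moduli of the coefficients.
If $s$ is arc length, the displayed system gives
\[
 \frac{d}{ds}\|\Xi\|_z\le
 \Bigl(k+\sum_j\Bigl|\re\Bigl(a_j\frac{dz}{ds}\Bigr)\Bigr|\Bigr)\|\Xi\|_z .
\]
Taking the exterior product with $\zeta_1(z)$ does not increase
$\|\cdot\|_z$. Start with $\Xi=1$, travel along $\Gamma$, and multiply by
$\zeta_1(z_l)$ on passing each $z_l$. The final form is
$p\,\zeta_1(z_*)\wedge\dots\wedge\zeta_k(z_*)$, where
$\ln|p|\le2\sum_j\Var_\Gamma\ln|W_j|+k|\Gamma|$. Evaluate it on
$(f_1,\dots,f_k)$.
\end{proof}

\begin{lemma}[Gaussian determinants]\label{lem:gauss}
Let $E$ be a finite-dimensional Hermitian space, and let $E_\R$ be the fixed
space of an antilinear isometric involution. Let $\sigma\ne0$ be a decomposable
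alternating $r$-form on $E$. For independent standard Gaussian vectors
$g_1,\dots,g_r\in E_\R$,
\[
 \EE\left|\ln\frac{|\sigma(g_1,\dots,g_r)|^2}{r!\,\|\sigma\|^2}\right|
 \le C\ln(2r).
\]
\end{lemma}

\begin{proof}
Write $\sigma=\|\sigma\|\,\alpha_1\wedge\dots\wedge\alpha_r$ with the $\alpha_i$
orthonormal. The contraction of $\sigma$ with $g_1$ is decomposable, and its
squared norm is $\|\sigma\|^2Q$, where $Q=\sum_i|\alpha_i(g_1)|^2$. This real
quadratic form has trace $r$ and eigenvalues in $[0,1]$. Hence $Q/r$ has mean
$1$ and variance at most $2/r$, and $\EE e^{-sQ}\le(1+2s)^{-r/2}$ for $s\ge0$.
The last estimate gives
\[
 \mathbb P(Q\le qr)\le(qe^{1-q})^{r/2}\qquad(0<q<1).
\]
Use this tail bound on $\{Q<r/2\}$ and Taylor's formula for the logarithm on
$\{Q\ge r/2\}$. We obtain
\[
 |\EE\ln(Q/r)|\le C/r,\qquad \EE\ln^2(Q/r)\le C/r .
\]
Now contract successively with $g_2,\dots,g_r$. The logarithm in the statement
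is a sum of $r$ terms. Their conditional means and conditional variances are
bounded in modulus by $C/r,C/(r-1),\dots,C$. Its $L^2$ norm is therefore at
most $C\ln(2r)$.
\end{proof}

\section{A Descartes rule for long annuli}\label{sec:descartes}

We work in a vertical strip, which will be the universal cover of an annulus.
Let $K\ge2$. Let $\cE\subset\R$ be a union of at most $K$ cosets of $\Z$, whose
distinct elements are at least $(2K)^{-4}$ apart. Consider functions
\begin{equation}\label{eq:series}
 y(z)=\sum_{\mu\in\cE}P_\mu(z)e^{\mu z},
\end{equation}
where each $P_\mu$ is a real polynomial of degree at most one, and
$\sum_\mu P_\mu^{(a)}(0)e^{\mu z}$ converges absolutely in the strip for
$a=0,1$. Let $U$ be a real vector space of such functions, of dimension
$k\le K$. Assume that $U$ is a direct sum of subspaces, each of which uses
exponents from only one coset.

For real $x$ in the strip, at distance more than $2$ from its boundary, put
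\[
 \xi^x_{\mu,a}(y)=P_\mu^{(a)}(x)\,e^{\mu x+2|\mu|}\quad(a=0,1),\qquad
 \|y\|_x=\max_{\mu,a}|\xi^x_{\mu,a}(y)| .
\]
These functionals separate the points of $U$ and tend to zero as
$|\mu|\to\infty$. Fix a basis of $U$. Choose a set $\cB(x)$ of $k$ pairs
$(\mu,a)$ whose functionals have determinant of maximal modulus on this basis.
Let $D(x)$ be the logarithm of that modulus, and put
\[
 e(x)=\sum_{(\mu,a)\in\cB(x)}\mu .
\]
The determinant factors over the cosets. By Cramer's rule, the basis of $U$
dual to $\cB(x)$ consists of vectors with $\|y\|_x\le1$. Consequently
\begin{equation}\label{eq:cramer}
 \|y\|_x\le K\max_{(\mu,a)\in\cB(x)}|\xi^x_{\mu,a}(y)|\qquad(y\in U).
\end{equation}
A change of base point is given by
\begin{equation}\label{eq:shift}
 \xi^x_{\mu,1}=e^{\mu(x-x')}\xi^{x'}_{\mu,1},\qquad
 \xi^x_{\mu,0}=e^{\mu(x-x')}\bigl(\xi^{x'}_{\mu,0}+(x-x')\xi^{x'}_{\mu,1}\bigr).
\end{equation}
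Expanding the determinant of $\cB(x)$ with \eqref{eq:shift} yields
\begin{equation}\label{eq:convex}
 D(x')\ge D(x)+e(x)(x'-x)-K\ln(1+|x'-x|).
\end{equation}

\begin{theorem}[Descartes rule]\label{thm:descartes}
There is an absolute constant $C_0$ with the following property. Suppose that
$x_-<x_+$, $M\ge K$, and $e(x_+)-e(x_-)\le M$. If $\ell\ge C_0K\ln M$, then
every nonzero $y\in U$ has at most $8M$ zeros in $[x_-+\ell,\,x_+-\ell]$.
\end{theorem}

\begin{proof}
After a translation, $x_+=0$ and $x_-=-L$, and we may assume $L\ge2\ell$. The
hypotheses are preserved by the reflection $z\mapsto-L-z$. It therefore suffices
to bound the number of zeros in $[-L/2,-\ell]$ by $4M$. We take $C_0$ large
enough that $100K^2(1+L)^2\le e^{L/4}$.

\emph{Step 1: the exceptional exponents.}
Fix $\nu\in\cE$, and work in the summand $U'$ of $U$ that belongs to the coset
$\nu+\Z$. In this step, $\cB(x)$ denotes the pairs in this coset. Define
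\begin{align*}
 U^-&=\{y\in U':\xi^{0}_{\mu,a}(y)=0\text{ for }(\mu,a)\in\cB(0),\ \mu\ge\nu\},\\
 U^+&=\{y\in U':\xi^{-L}_{\mu,a}(y)=0\text{ for }(\mu,a)\in\cB(-L),\ \mu\le\nu\}.
\end{align*}
Let $y=y^-+y^+$ with $y^\pm\in U^\pm$. Put $\epsilon=(1+L)e^{-L}$ and
\begin{gather*}
 \alpha=\|y^-\|_0,\qquad \beta=e^{\nu L}\|y^+\|_{-L},\\
 \alpha_0=\max_{\mu<\nu,\,a}|\xi^0_{\mu,a}(y)|,\qquad
 \beta_0=e^{\nu L}\max_{\mu>\nu,\,a}|\xi^{-L}_{\mu,a}(y)|.
\end{gather*}
Distinct exponents in the coset differ by at least one. Thus \eqref{eq:cramer}
and \eqref{eq:shift} give $\alpha\le K(\alpha_0+\epsilon\beta)$ and
$\beta\le K(\beta_0+\epsilon\alpha)$. It follows that
\begin{equation}\label{eq:splitting}
 \alpha\le2K\alpha_0+2K^2\epsilon\beta_0,\qquad
 \beta\le2K\beta_0+2K^2\epsilon\alpha_0 .
\end{equation}
The case $y=0$ shows that $U^-\cap U^+=0$. The codimension of $U^-\oplus U^+$ in
$U'$ is therefore
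\[
 d(\nu)=\bigl|\{(\mu,a)\in\cB(0):\mu\ge\nu\}\bigr|
       -\bigl|\{(\mu,a)\in\cB(-L):\mu>\nu\}\bigr|\ \ge0 .
\]
Summing over $\nu$ in all cosets gives
$\sum_{\nu\in\cE}d(\nu)=k+e(0)-e(-L)\le2M$. Hence the set
$\cA=\{\nu\in\cE:d(\nu)>0\}$ has at most $2M$ elements.

\emph{Step 2: perturbed monomials.}
For $y\in U'$, put $q_\mu=\max_a|\xi^0_{\mu,a}(y)|$. If $\nu\notin\cA$, then $y$
has a splitting as in Step~1, and $q_\nu\le\alpha+(1+L)\beta$. By
\eqref{eq:splitting} and \eqref{eq:shift},
\[
 q_\nu\le3K\max_{\mu<\nu}q_\mu
 +3K(1+L)^2\max_{\mu>\nu}e^{-(\mu-\nu)L}q_\mu .
\]
Define $w(l)=\min\{(12K)^l,e^{3lL/4}\}$ for $l\in\Z$. Then
$w(l)w(l')\le w(l+l')$, and the last inequality implies
\begin{equation}\label{eq:contraction}
 q_\nu\le\tfrac12\max_{\mu}w(\nu-\mu)q_\mu\qquad(\nu\notin\cA).
\end{equation}
Fix $\nu$. The quantities $w(\nu-\mu)q_\mu$ tend to zero as $|\mu|\to\infty$,
because $-\ln(12K)$ and $-3L/4$ lie in $[-L,0]$. If their maximum is positive,
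then \eqref{eq:contraction} and $w(l)w(l')\le w(l+l')$ show that it can be
attained only at an element of $\cA$. Therefore, for all $y\in U'$,
\[
 |P_\nu^{(a)}(0)|\le\max_{\mu\in\cA\cap(\nu+\Z),\,a'}
 e^{2|\nu-\mu|}\,w(\nu-\mu)\,|P_\mu^{(a')}(0)| .
\]
By the Hahn--Banach theorem, $P_\nu^{(a)}(0)$ is a real linear combination of the
functionals $P_\mu^{(a')}(0)$ on the right. Its coefficients have modulus at
most $e^{2|\nu-\mu|}w(\nu-\mu)$. Substitute these combinations into
\eqref{eq:series} for all $\nu\notin\cA$. On $[-L/2,-\ell]$, the space $U$ is then
contained in the span of the functions
\[
 \varphi_{\mu,a}(z)=e^{\mu z}\Bigl(z^a+\sum_{l\ne0}Q_{\mu,a,l}(z)e^{lz}\Bigr),
 \qquad\mu\in\cA,\quad a=0,1 .
\]
Here each $Q_{\mu,a,l}$ is a real polynomial of degree at most one, with
coefficients bounded by $e^{2|l|}w(l)$. For $x\in[-L/2,-\ell]$ we have
\begin{equation}\label{eq:tails}
 e^{2|l|}w(l)e^{lx}\le\bigl(12e^2Ke^{-|x|/2}\bigr)^{|l|}.
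\end{equation}

\emph{Step 3: the Wronskians do not vanish.}
Order the $\varphi_{\mu,a}$ so that $\varphi_{\mu,0}$ precedes $\varphi_{\mu,1}$.
Suppose that the Wronskian of the first $j\le4M$ of them vanishes at
$x\in[-L/2,-\ell]$. Then there is a polynomial $p\ne0$ of degree less than $j$
such that
\begin{equation}\label{eq:annihilate}
 \bigl(p(d/dz)\varphi_{\mu,a}\bigr)(x)=0
\end{equation}
for these $j$ pairs. List their exponents with repetition as
$\mu_1,\dots,\mu_j$, and set
\[
 \Psi(s)=\prod_{i=1}^j(1+|s-\mu_i|),\qquad
 \|p\|=\max_{(\mu,a)}\frac{|p^{(a)}(\mu)|}{\Psi(\mu)},
\]
where the maximum is over the same pairs. By Hermite interpolation,
$\|p\|>0$.

A unit interval contains at most $2K$ of the $\mu_i$, and distinct values are
$(2K)^{-4}$-separated. Hence there is $\Lambda\le e^{CK\ln M}$, with
$\Lambda\ge4j$, such that for every $\mu\in\{\mu_i\}$,
\[
 \prod_{\mu_i\ne\mu}\Bigl(1+\frac1{|\mu-\mu_i|}\Bigr)\le\Lambda,\qquad
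 \sum_{i}\frac1{1+|\mu-\mu_i|}\le\ln\Lambda .
\]
The first bound also gives $\sum_{\mu_i\neq\mu}|\mu-\mu_i|^{-1}\le\Lambda$. So
every coefficient in the partial fraction expansion of $p(s)/\prod_i(s-\mu_i)$
has modulus at most $2\Lambda^2\|p\|$. It follows that
$|p(s)|\le\Lambda^3\|p\|\Psi(s)$ for all complex $s$. The second bound gives
$\Psi(s)\le\Lambda^{|s-\mu|}\Psi(\mu)$. By Cauchy's estimate,
\[
 |p(\mu+l)|,\ |p'(\mu+l)|\le\Lambda^{5|l|}\|p\|\Psi(\mu)\qquad(l\in\Z\setminus\{0\}).
\]

Divide \eqref{eq:annihilate} by $e^{\mu x}$. The principal term is $p(\mu)$ for
$a=0$ and $xp(\mu)+p'(\mu)$ for $a=1$. Estimating the other terms by
\eqref{eq:tails}, we obtain
\[
 \|p\|\le(2+|x|)^2\sum_{l\ne0}\bigl(12e^2K\Lambda^5e^{-|x|/2}\bigr)^{|l|}\,\|p\| .
\]
Since $|x|\ge C_0K\ln M$, the factor on the right is less than one when $C_0$ is
large. This is a contradiction. Thus none of the successive Wronskians
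vanishes, and Lemma~\ref{lem:rolle} gives at most $2|\cA|\le4M$ zeros.
\end{proof}

\section{Hodge potentials of a generic pencil}\label{sec:hodge}

\subsection{Periods and their singularities}

Let $n\ge3$, and homogenize $A,B,V$ in degree $n$. In $\CC\mathbb P^2$, consider
the curves $X_t=\{A=tB\}$, the curve $\cP_1=\{V=0\}$, and the line at infinity
$\cP_2$. Put $\cP=\cP_1\cup\cP_2$. We call the data \emph{generic} if the following
conditions hold.
\begin{enumerate}
\item[(1)] The $X_t$ form a Lefschetz pencil. Thus the base points are simple,
and there are $3(n-1)^2$ singular members, each with one node.
\item[(2)] The curve $\cP_1$ is smooth and transversal to $\cP_2$, and $\cP$
contains no base point and no node of the pencil.
\item[(3)] A member passing through a point of $\cP_1\cap\cP_2$ is transversal to
both curves there. The member $X_\infty$ is smooth, avoids $\cP_1\cap\cP_2$, and is
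transversal to $\cP$.
\end{enumerate}
These conditions hold on a nonempty Zariski-open set of triples $(A,B,V)$, so
generic real triples are dense. In Sections~\ref{sec:hodge} and~\ref{sec:local}
the data are generic, and
\[
 K=6n^2,\qquad N=K^2+nm .
\]

Let $\Sigma\subset\CC$ consist of the values of $F$ at the nodes, at the critical
points of $F|_{\cP_1}$ and $F|_{\cP_2}$, and at $\cP_1\cap\cP_2$. By the
Riemann--Hurwitz formula, the total ramification is $3n^2-3n$ on $\cP_1$ and
$2n-2$ on $\cP_2$. In particular, $|\Sigma|\le K$. Over
$\Omega=\CC\setminus\Sigma$, the spaces $H_1(X_t\setminus\cP,\CC)$ form a local
system of rank at most $K$. A flat section $\gamma$ defines the period
$I_\gamma(t)=\int_\gamma\omega$. Let $\cV$ be the space of periods, of dimension
$k\le K$. We may assume $k\ge1$.

\begin{lemma}\label{lem:poles}
There are numbers $a_c\ge0$ with $\sum_{c\in\Sigma}a_c\le CN$ such that every
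Wronskian of periods is $O(|t-c|^{-a_c})$ on a slit disc at $c$. At infinity,
every Wronskian of periods is bounded.
\end{lemma}

\begin{proof}
Remove from $X_c$ small neighborhoods of its node, of its tangencies with $\cP$,
and of its points in $\cP_1\cap\cP_2$. Cycles in the remaining part have periods
holomorphic at $c$. To generate the homology of a nearby fiber, it suffices to
add the following exceptional cycles:
\begin{itemize}
\item one cycle passing through the neighborhood of the node;
\item $r-1$ loops around the colliding punctures at a tangency of order $r$;
\item one such loop at each point of $\cP_1\cap\cP_2$.
\end{itemize}
Over all $c$ there are at most $K$ exceptional cycles. At most $3n$ of them are
attached to points of $\cP_2$.

The cycle through the node has bounded period. At a tangency of order $r$, the
polar branch is $\{t-c=w^r\}$ in suitable local coordinates $(t,w)$. We take loops
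of radius comparable to $|t-c|^{1/r}$. At a point of $\cP_1\cap\cP_2$, we take a loop
of radius comparable to $|t-c|$. On all these loops, the local equations of the
polar branches have modulus comparable to $|t-c|$. The form $\omega$ has a pole
of order at most $1$ on $\cP_1$ and at most $m+2$ on $\cP_2$. Hence the
exceptional periods are $O(|t-c|^{-1})$, or $O(|t-c|^{-m-3})$ for cycles attached
to $\cP_2$.

Each derivative costs one more power of $|t-c|$, and fewer than $K$ derivatives
occur. A Wronskian is alternating, so each exceptional cycle contributes at most
once to each term of its expansion. We may therefore take
$\sum a_c\le K^2+3n(m+2)$. By condition (3), all periods are holomorphic at
infinity.
\end{proof}

\subsection{The metric}

Let $E^0\subset H_1(X_t\setminus\cP,\CC)$ be spanned by the loops around the
punctures. The quotient is $E^1=H_1(X_t,\CC)$. We give $E^0$ the flat Hermitian
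metric induced by the permutation representation on the punctures. We give
$E^1$ the Hodge metric, which is dual to the $L^2$ norm on harmonic forms. Let
$\rho\,|dt|$ be the hyperbolic metric of $\Omega$, so that
$\Delta\ln\rho=\rho^2$. The following facts are standard in Hodge theory; we
include the proof to make the uniformity explicit.

\begin{lemma}\label{lem:metric}
Let $E$ be $E^0$ or $E^1$, and let $\sigma\not\equiv0$ be a local section of
$\bigwedge^rE^*$.
\begin{enumerate}
\item[(a)] If $\sigma$ is flat, then $\ln\|\sigma\|$ is $Cr$-Lipschitz for the
hyperbolic metric.
\item[(b)] If $\sigma$ is holomorphic, then $\Delta\ln\|\sigma\|\ge-Cr\rho^2$ as a
distribution.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $E^1$ needs an argument. Uniformize $\Omega$ by the unit disc, with the point
under consideration at $0$. Choose a real symplectic flat basis in which the
period matrix $\tau=\tau_1+i\tau_2$ equals $i\,\mathrm{Id}$ at $0$. Up to the
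convention for the basis, the Gram matrix of the metric is
\[
 \begin{pmatrix}\tau_2^{-1}&\tau_2^{-1}\tau_1\\
 \tau_1\tau_2^{-1}&\tau_2+\tau_1\tau_2^{-1}\tau_1\end{pmatrix}.
\]
The matrix $(\tau-i)(\tau+i)^{-1}$ is holomorphic, vanishes at $0$, and has
operator norm less than one. By Cauchy's estimates, the first and second
derivatives of the Gram matrix at $0$ have operator norm at most $C$. The same
is then true of the Chern curvature. On $\bigwedge^rE^*$, the bounds for the first
derivative and the curvature are multiplied by at most $r$. This gives (a).
Statement (b) follows because curvature decreases in holomorphic subbundles.
\end{proof}

\subsection{Potentials and random Wronskians}

Let $\cV_0\subset\cV$ be the space of periods over $E^0$, and let
$h_1,\dots,h_{k_0}$ be a basis of $\cV_0$. For $1\le j\le k$, define an alternating
form $\sigma_j(t)$ by
\begin{align*}
 \sigma_j(\gamma_1,\dots,\gamma_j)&=W(I_{\gamma_1},\dots,I_{\gamma_j})
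 &&\text{on }E^0,\quad j\le k_0,\\
 \sigma_j(\gamma_{k_0+1},\dots,\gamma_j)
 &=W(h_1,\dots,h_{k_0},I_{\gamma_{k_0+1}},\dots,I_{\gamma_j})
 &&\text{on }E^1,\quad j>k_0 .
\end{align*}
The second expression does not depend on the lifts of the $\gamma_i$. Each
$\sigma_j$ is holomorphic, decomposable, and not identically zero. Since $\cV_0$
has finite monodromy, the function
\[
 u_j=\ln\|\sigma_j\|
\]
is single-valued on $\Omega$.

\begin{proposition}[Potential representation]\label{prop:potential}
There are signed measures $\lambda_j$ on $\CC$, of total variation at most $CN$,
such that
\begin{equation}\label{eq:potential}
 u_j(t)=\mathrm{const}+\int\bigl(\ln|t-\zeta|-\ln^+|\zeta|\bigr)\,d\lambda_j(\zeta).
\end{equation}
In particular, $\lambda=\sum_j|\lambda_j|$ has total mass at most $CKN$.
\end{proposition}

\begin{proof}
On a slit disc at $c\in\Sigma$, the hyperbolic distance from a fixed point is
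$O(\ln|\ln|t-c||)$. Lemmas~\ref{lem:poles} and~\ref{lem:metric}(a) give
$u_j\le-(a_c+1)\ln|t-c|+O(1)$. Near infinity, $u_j$ is bounded above. Put
\[
 v=CK\Bigl(\ln\rho+\sum_c\ln|t-c|\Bigr)+\sum_c(a_c+1)\ln|t-c| ,
\]
with $C$ as in Lemma~\ref{lem:metric}(b). Both $v$ and $u_j+v$ are subharmonic on
$\Omega$. They are bounded above near $\Sigma$, because $\rho=O(|t-c|^{-1})$ there.
So they extend subharmonically to $\CC$. Each is at most $CN\ln|t|+O(1)$ near
infinity. Such a function is, up to a constant, the logarithmic potential of a
positive measure of mass at most $CN$. Subtract the two representations.
\end{proof}

\begin{lemma}[Random bases]\label{lem:random}
Let $t_0\in\Omega$ be real. There is a random basis $f_1,\dots,f_k$ of $\cV$, real
on the real axis near $t_0$, and there are random constants $\kappa_j$, with the
following property. Continue the basis along a path of hyperbolic length at most
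$\epsilon$ to a point $t$ with $u_j(t)>-\infty$. Then
\begin{equation}\label{eq:random}
 \EE\bigl|\ln|W_j(t)|-u_j(t)-\kappa_j\bigr|\le C(\ln K+K\epsilon).
\end{equation}
\end{lemma}

\begin{proof}
Complex conjugation of $X_{t_0}$, combined with conjugation of scalars, is an
antilinear involution of homology. It is isometric on $E^0$ and $E^1$, and its
fixed vectors have real periods near $t_0$. Take $k_0$ independent standard
Gaussian vectors in the fixed space of $E^0$. Take $k-k_0$ more in the fixed space
of $E^1$, and lift them to fixed vectors. Almost surely, the periods of these $k$
vectors form a basis of $\cV$.

Up to a nonzero factor independent of $t$, the Wronskian $W_j(t)$ is the value of
$\sigma_j(t)$ on Gaussian vectors. Apply Lemma~\ref{lem:gauss} with the metric at
$t_0$. By Lemma~\ref{lem:metric}(a), replacing that metric by the metric at $t$
changes $\ln\|\sigma_j(t)\|$ by at most $CK\epsilon$.
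\end{proof}

\section{Local zero counts}\label{sec:local}

A \emph{real period} on an interval in $\Omega\cap\R$ is a branch of an element of
$\cV$ that is real on that interval.

\subsection{Short intervals}

\begin{proposition}\label{prop:short}
Let $t_0\in\R$, and let $\mathcal D=\{|t-t_0|\le r\}\subset\Omega$. Suppose that every
radius of $\mathcal D$ has hyperbolic length at most $\epsilon$. Then a nonzero real
period has at most
\[
 C\bigl(K\ln K+K^2\epsilon+\lambda(\mathcal D)\bigr)
\]
zeros in $[t_0-r/2,\,t_0+r/2]$.
\end{proposition}

\begin{proof}
Choose a smooth function $0\le\chi\le1$, supported in $\mathcal D$, that equals one on
the concentric disc of radius $r/2$ and satisfies $\int|\Delta\chi|\le C$. Use the
basis of Lemma~\ref{lem:random}. By \eqref{eq:potential} and \eqref{eq:random},
\[
 \EE\,\#W_j\le\frac1{2\pi}\,\EE\int\ln|W_j|\,\Delta\chi
 \le|\lambda_j|(\mathcal D)+C(\ln K+K\epsilon).
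\]
Sum over $j$, choose a basis for which the sum is at most its expectation, and
apply Lemma~\ref{lem:rolle}.
\end{proof}

\subsection{Long annuli}

We first determine the monodromy around a long annulus. Three results on a
surface $S$ of finite type, with Euler characteristic $\chi(S)<0$, are needed.
\begin{enumerate}
\item[(i)] A holomorphic map from the disc to the Teichm\"uller space of $S$ is
$C$-Lipschitz from the hyperbolic metric to the Teichm\"uller metric. This
follows from Royden's theorem; see \cite[Chapter 7]{Gardiner}.
\item[(ii)] Either a power of a given mapping class is a product of Dehn twists
about disjoint curves, or a power restricts to a pseudo-Anosov map on a
component of its reduction. A pseudo-Anosov component with stretch factor
$\vartheta$ forces that power to move every point of Teichm\"uller space by at
least $C^{-1}\ln\vartheta$; see \cite[Chapters 12--14]{FM}.
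\item[(iii)] A pseudo-Anosov map of $S$ has
$\ln\vartheta\ge\ln2/(6|\chi(S)|)$; see \cite{Penner}.
\end{enumerate}

\begin{lemma}\label{lem:monodromy}
Let $T$ be the monodromy on $H_1(X_t\setminus\cP,\Z)$ along a loop in $\Omega$ of
hyperbolic length less than $1/(CK)$, where $C$ is a sufficiently large absolute
constant. Then $(T^q-1)^2=0$ for some $q\ge1$, and every eigenvalue of $T$ is a
root of unity of order at most $2K^2$.
\end{lemma}

\begin{proof}
Suppose that the mapping class of the loop has a pseudo-Anosov component $S'$
whose orbit consists of $r$ components. Then $r|\chi(S')|\le K$. Apply (ii) and
(iii) to the $r$th power. The mapping class itself must move every point of
Teichm\"uller space by at least $1/(CK)$. For a sufficiently short loop, this
contradicts (i). Hence a power is a product of twists about disjoint curves.
These curves have zero intersection numbers, so $(T^q-1)^2=0$. An eigenvalue of
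order $q'$ has degree $\varphi(q')\le K$ over $\mathbb Q$, and
$\varphi(q')\ge\sqrt{q'/2}$.
\end{proof}

\begin{proposition}\label{prop:long}
There is an absolute constant $C_1$ with the following property. Put
$b=C_1K\ln N$. Let $p\in\R$ and $x_1<x_2$, and suppose that the annulus
\[
 e^{x_1-b}<|t-p|<e^{x_2+b}
\]
is disjoint from $\Sigma$. Then a nonzero real period has at most $CN$ zeros on
either of the two real segments $e^{x_1}\le|t-p|\le e^{x_2}$.
\end{proposition}

\begin{proof}
Put $t=p\pm e^z$, and regard $\cV$ as a space of functions on the strip
$x_1-b<\re z<x_2+b$. At distance $s$ from the boundary of the strip, the pullback of
$\rho\,|dt|$ is at most $Cs^{-1}|dz|$, by the Schwarz lemma. Wronskians will be
taken with respect to $z$. This adds $\binom j2\re z$ to $\ln|W_j|$.

\emph{Step 1: Laurent expansions.}
For $C_1$ large, Lemma~\ref{lem:monodromy} applies to $(Ty)(z)=y(z+2\pi i)$. Let
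$\cE$ be the set of real $\mu$ for which $e^{2\pi i\mu}$ is an eigenvalue of $T$
on $\cV$. Its elements are at least $1/(4K^4)$ apart.

On a generalized eigenspace, write $T=e^{2\pi i\mu}(1+2\pi i\,\cN)$ with
$\cN^2=0$. Both $\cN y$ and $y-z\,\cN y$ are then $e^{\mu z}$ times a
$2\pi i$-periodic function. Hence $y$ has an expansion \eqref{eq:series} with
complex coefficients. The map $y(z)\mapsto\overline{y(\bar z)}$ preserves $\cV$ and
conjugates these coefficients. The real periods therefore form a space $U$ as in
Section~\ref{sec:descartes}.

We shall prove that, with $C$ independent of $C_1$,
\begin{equation}\label{eq:ebound}
 |e(x)|\le CN\qquad(x_1-b/2\le x\le x_2+b/2).
\end{equation}
The proposition then follows from Theorem~\ref{thm:descartes}, with
$x_-=x_1-b/2$, $x_+=x_2+b/2$, and $\ell=b/2$, once $C_1$ is large enough. All
points used below are at distance at least $K$ from the boundary of the strip.

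Let $W$ be the Wronskian of the fixed basis of $U$. Its modulus is
$2\pi i$-periodic. Put
\[
 \phi(x)=\frac1{2\pi}\int_0^{2\pi}\ln|W(x+i\theta)|\,d\theta .
\]
The form $\sigma_k$ equals $e^{-\binom k2z}W$ times a flat form. By Jensen's
formula, \eqref{eq:potential}, and Lemma~\ref{lem:metric}(a), the function $\phi$
is $CN$-Lipschitz.

\emph{Step 2: a lower bound for $D$.}
Let $y$ belong to the basis dual to $\cB(x)$. It uses a single coset, and
$\|y\|_x\le1$. Summing \eqref{eq:series} gives $|y(z)|\le C$ for
$|\re z-x|\le1$ and $|\im z|\le8$. The Wronskian of this basis is
$\pm e^{-D(x)}W$. Cauchy's estimates and the expansion of the determinant give
\begin{equation}\label{eq:lower}
 D(x)\ge\phi(x)-CK^2\ln K .
\end{equation}

\emph{Step 3: an upper bound for $D$.}
Define
\[
 M_j(x)=\int e^{-|x-\ln|\zeta-p||}\,d|\lambda_j|(\zeta).
\]
The integral of $\sum_jM_j$ over $\R$ is at most $CKN$. Hence every interval of
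length $K$ contains a point $x$ with $\sum_jM_j(x)\le CN$. We claim that, at such a
point,
\begin{equation}\label{eq:upper}
 D(x)\le\phi(x)+CKN .
\end{equation}

Consider the rectangle
\[
 \mathcal R=\{|\re z-x|\le4,\ -2\le\im z\le4\pi K+1\}.
\]
In \eqref{eq:potential}, subtract from $\ln|t-\zeta|$ the function $\re z$ if
$|\zeta-p|\le e^x$, and the constant $\ln|\zeta-p|$ otherwise. The difference has
$L^1(\mathcal R)$ norm at most $CKe^{-|x-\ln|\zeta-p||}$. Thus $u_j$ is within
$CKM_j(x)$, in $L^1(\mathcal R)$, of an affine function of $\re z$ whose slope is at
most $CN$ in modulus.

Take the random basis of Lemma~\ref{lem:random} at $z=x$. The segments from $x$ to
points of $\mathcal R$ have hyperbolic length at most $C$. By \eqref{eq:random}, there
are subharmonic functions
\[
 \psi_j=\ln|W_j|-s_j\re z-\kappa_j',\qquad |s_j|\le CN,
\]
with $\kappa_j'$ constant in $z$, such that
$\EE\|\psi_j\|_{L^1(\mathcal R)}\le CK(K+M_j(x))$. Fix a basis for which
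$\sum_j\|\psi_j\|_{L^1(\mathcal R)}\le CKN$.

By the Riesz decomposition, the $L^1$ norm of the gradient of a subharmonic
function on a disc of radius $1/2$ is at most $C$ times its $L^1$ norm on the
concentric unit disc. Therefore $\sum_j\int|\nabla\psi_j|\le CKN$, where the integral
is over $\{|\re z-x|\le3,\ -1\le\im z\le4\pi K\}$. For $h\in[2,3]$ and
$\theta_0\in[-1,0]$, let $\Gamma$ be the polygonal arc with successive vertices
\[
 x-h+4\pi Ki,\qquad x-h+i\theta_0,\qquad x+h+i\theta_0,\qquad x+h+4\pi Ki .
\]
By averaging, we can choose $h$ and $\theta_0$ so that $\Gamma$ avoids the zeros of
all $W_j$ and $\sum_j\Var_\Gamma\psi_j\le CKN$. The terms $s_j\re z$ vary only on the
horizontal side, so also $\sum_j\Var_\Gamma\ln|W_j|\le CKN$.

A change of basis multiplies $W_k$ and all evaluation determinants by the same
constant. Moreover, $\ln|W|$ at the endpoint of $\Gamma$ differs from $\phi(x+h)$ by
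at most $\Var_\Gamma\ln|W|$. For the fixed basis $y_1,\dots,y_k$ of $U$,
Lemma~\ref{lem:evaluation} now gives
\begin{equation}\label{eq:evaluations}
 \ln\bigl|\det(y_i(z_l))\bigr|\le\phi(x)+CKN\qquad(z_1,\dots,z_k\in\Gamma).
\end{equation}

It remains to express the functionals $\xi^x_{\mu,a}$ through evaluations. Let
$\pi_\mu$ be the projection to the generalized eigenspace of $e^{2\pi i\mu}$. By
Hermite interpolation at the eigenvalues, $\pi_\mu$ and $\cN\pi_\mu$ are
polynomials in $T$ of degree less than $2K$. The separation of the eigenvalues
bounds the sum of the moduli of their coefficients by $e^{CK\ln K}$. Put $x'=x+h$ if
$\mu\ge0$, and $x'=x-h$ if $\mu<0$. With $z=x'+i\theta$, we have
\begin{align*}
 P_\mu'\,e^{\mu x'}&=\frac1{2\pi}\int_0^{2\pi}(\cN\pi_\mu y)(z)\,
 e^{-i\mu\theta}\,d\theta,\\
 P_\mu(x)\,e^{\mu x'}&=\frac1{2\pi}\int_0^{2\pi}
 \bigl[(\pi_\mu y)(z)-(z-x)(\cN\pi_\mu y)(z)\bigr]e^{-i\mu\theta}\,d\theta .
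\end{align*}
Since $\mu x+2|\mu|\le\mu x'$, each $\xi^x_{\mu,a}$ is integration against a complex
measure on $\Gamma$ of mass at most $e^{CK\ln K}$. Multilinearity and
\eqref{eq:evaluations} prove \eqref{eq:upper}, because $K^2\ln K\le KN$.

\emph{Step 4: the slopes.}
Given $x$ as in \eqref{eq:ebound}, choose $x'\in[x+K,x+2K]$ at which
\eqref{eq:upper} holds. By \eqref{eq:convex}, \eqref{eq:lower}, and the Lipschitz
bound for $\phi$, we have $e(x)(x'-x)\le CKN$. Hence $e(x)\le CN$. A point
$x'\in[x-2K,x-K]$ gives $e(x)\ge-CN$ in the same way. This proves
\eqref{eq:ebound}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The number of scales}

We continue with generic data. Let
\[
 R=\{\re c,\ \re c+\im c,\ \re c-\im c:c\in\Sigma\}.
\]
Then $R$ contains $\Sigma\cap\R$, and $|R|\le3K$. For $p\in\R$ and $c\in\Sigma$, one of
the points $\re c\pm\im c$ is at distance between $|c-p|$ and $\sqrt2\,|c-p|$ from
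$p$.

Call the bounded components of $\R\setminus R$ \emph{gaps}. Cut each gap at its
midpoint. Together with the two unbounded components, this gives at most $6K$
intervals of the form
\[
 J=\{p\pm e^x:x\le\ln h\},\qquad p\in R,\quad0<h\le\infty .
\]
For each such $J$, define the set of scales
\[
 \cL_J=\bigl\{\,l=\lfloor\ln|p'-p|\rfloor:\ p'\in R\setminus\{p\},\ e^l\le2h\,\bigr\}.
\]

\begin{lemma}\label{lem:scales}
We have $\sum_J|\cL_J|\le CK$.
\end{lemma}

\begin{proof}
Each of the two unbounded intervals contributes at most $|R|$. Let $J$ be bounded
and $l\in\cL_J$. The segment from $p$ to the corresponding point $p'$ is made of
gaps $G$ of length less than $e^{l+1}$, and $\sum e^{-l}|G|\ge1$.

Now fix $G$ and $l$. Any $J$ that uses this pair is half of a gap of length at
least $e^l$, and its endpoint $p$ is within $e^{l+1}$ of $G$. There are at most $C$
such intervals. The total contribution of $G$ is therefore at most
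$C\sum_{l:\,e^{l+1}>|G|}e^{-l}|G|\le C$. There are fewer than $3K$ gaps.
\end{proof}

\subsection{Summation of the local bounds}

Fix $J$, and let $\beta(x)$ be the distance from $x\le\ln h$ to $\cL_J$. If
$h<\infty$, then $\lfloor\ln2h\rfloor\in\cL_J$. By the choice of $R$, it follows in
every case that the annulus
\begin{equation}\label{eq:free}
 \bigl|\ln|t-p|-x\bigr|<\beta(x)-2
\end{equation}
is disjoint from $\Sigma$. Let $b$ be as in Proposition~\ref{prop:long}.

The set $\{\beta\ge b+2\}$ has at most $|\cL_J|+1$ components.
Proposition~\ref{prop:long} applies to every compact subinterval of each
component. Hence a nonzero real period has at most $C(|\cL_J|+1)N$ zeros on the
corresponding part of $J$.

We cover the rest of $J$ by short intervals. Let $x$ run through an arithmetic
progression of step $1/5$, ending at $\ln h$ if $h<\infty$, and keep the points with
$\beta(x)\le b+3$. Let $\mathcal D_x$ be the closed disc with center $p\pm e^x$ and
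radius $e^x/2$. The open concentric disc of radius $e^x$ avoids $\Sigma$, since $R$
contains the real parts of $\Sigma$. Together with \eqref{eq:free} and the Schwarz
lemma, this shows that the radii of $\mathcal D_x$ have hyperbolic length at most
$C/(1+\beta(x))$. The middle halves of the real diameters cover the rest of $J$.
By Proposition~\ref{prop:short}, the number of zeros there is at most
\begin{align*}
 &C\sum_x\Bigl(K\ln K+\frac{K^2}{1+\beta(x)}+\lambda(\mathcal D_x)\Bigr)\\
 &\qquad\le C|\cL_J|\bigl(bK\ln K+K^2\ln b\bigr)+C\sum_x\lambda(\mathcal D_x).
\end{align*}

The discs $\mathcal D_x$, over all $J$, have bounded overlap. Indeed, if
$\zeta\in\mathcal D_x$, then $\re\zeta$ lies in the component of $\R\setminus R$ that
contains $J$, and its distance to $R$ is comparable to $e^x$. The $\lambda$-terms
therefore add up to at most $CKN$. Lemma~\ref{lem:scales} now yields the following
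statement. There are numbers $Z_J$ such that every nonzero real period on $J$ has
at most $Z_J$ zeros, and
\begin{equation}\label{eq:total}
 |R|+\sum_JZ_J\le C\bigl(K^3\ln K\ln N+KN\bigr)\le C\,(n^6\ln^2n+n^3m).
\end{equation}
For the last inequality, use $\ln N\le3\ln K$ if $N\le K^3$. If $N>K^3$, use
$K^2\ln K\ln N\le N^{2/3}\ln^2N\le CN$.

On a period annulus, $I$ is analytic, and it is a real period away from $R$. If
$I\not\equiv0$, its number of distinct zeros is therefore at most \eqref{eq:total}.

To count all annuli, note that an oval over a point of $J$ is a component of
$X_t(\R)$ disjoint from $\cP$. It continues as such a component over the whole of
$J$. By Harnack's inequality, $X_t(\R)$ has at most $n^2$ components. Every oval
over a point of $R$ persists to nearby levels, so the same bound applies there.
The total number of isolated zeros is thus at most $n^2$ times \eqref{eq:total}.

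\subsection{Removing genericity}

Let the data be arbitrary. We may assume $n\ge3$ and $m\ge n+1$, since this changes
\eqref{eq:main} by at most a constant factor. Suppose that $I$ has an isolated zero
at each of $Z$ distinct ovals, where $Z$ is finite. Choose pairwise disjoint closed
annular neighborhoods of these ovals, foliated by ovals, such that $I\ne0$ on their
boundaries. After a possible change of sign of $\omega$, the function $I$ is
positive on a boundary oval of at least $Z/2$ of these neighborhoods.

Replace $\eta$ by $\eta-\varepsilon Vx\,dy$, with $\varepsilon>0$ small. This subtracts
from $I$ the enclosed area multiplied by $\varepsilon$. The new function changes sign
in at least $Z/2$ of the neighborhoods. These sign changes persist under a
sufficiently small perturbation of $(A,B,V)$, which we choose to be generic. If the
original ovals belong to one period annulus, they lie in a compact subannulus, and
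that subannulus persists as well.

The bounds for generic data therefore apply to $Z/2$. This proves both assertions of
Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:cycles}}

For every $r\ge2$, the proof of \cite[Theorem~1]{Lundberg} constructs data with $B=1$
and all degrees at most $12r$, for which \eqref{eq:I} has at least $r^4$ simple zeros
on one period annulus. This gives the lower bound for $Z(n,n)$. The upper bound is
\eqref{eq:main}.

For the second assertion, let $Y$ be the integrable field and $(P,Q)$ the
perturbation. Put $Y_F=(-F_y,F_x)$, which is proportional to $Y$. Up to orientation,
the first variation of $F$ along a closed orbit is
\[
 \oint\frac{\langle Y,Y_F\rangle}{|Y|^2}\,(P\,dy-Q\,dx).
\]
This has the form \eqref{eq:I} with $V=B^2|Y|^2$, which does not vanish on the orbits
under consideration, and with $n=m=4d$. By the Poincar\'e--Pontryagin theorem, each
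simple zero produces exactly one nearby limit cycle. The second assertion of
Theorem~\ref{thm:main} bounds their total number by $Cd^8\ln^2d$.\qed

\section*{Remark}

Theorem~\ref{thm:main} does not determine the exact order of $Z(n,n)$: the exponent
lies between $4$ and $6$. It counts distinct zeros, and it concerns first-order
Melnikov functions of rational first integrals. It gives no upper bound for $H(d)$
itself. Corollary~\ref{cor:cycles} shows that a lower bound for $H(d)$ exceeding
$d^8\ln^2d$ in order cannot come from simple first-order zeros attached to a
rational first integral of degree $O(d)$.

\end{document}
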